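\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\Qb{\overline{\Q}}
\def\sS{\mathcal S}
\def\sX{\mathcal X}
\def\sY{\mathcal Y}
\def\sG{\mathcal G}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Multiplier rigidity for automorphisms of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

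\begin{abstract}
We prove that an automorphism of positive entropy of a complex projective K3 surface is determined by the multipliers of its saddle periodic points, up to an invariant algebraic correspondence, unless it is a Kummer example. The periodic points are not marked, and it suffices that two spectra share a positive proportion of their elements. As a consequence we get the analogue of McMullen's rigidity theorem for K3 surfaces, with a uniform bound on the number of isospectral conjugacy classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $f$ be an automorphism of a complex projective K3 surface $X$, and let $\la(f)$ be the spectral radius of $f^*$ on $H^2(X,\R)$. The topological entropy of $f$ is $\log\la(f)$, and $f$ is called \emph{loxodromic} if $\la(f)>1$. We study how much of a loxodromic automorphism can be recovered from the eigenvalues at its periodic points.

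\subsection{Multiplier spectrum}
The \emph{multiplier} of a fixed point $x$ of $f^n$ is the unordered pair of eigenvalues of $Df^n(x)$. The point is a \emph{saddle} if one eigenvalue has modulus $>1$ and the other has modulus $<1$. Let $\sS_n(f)$ be the multiset of multipliers of the saddles fixed by $f^n$.

\begin{Def}
Let $f$ and $g$ be loxodromic automorphisms of projective K3 surfaces $X$ and $Y$.
\begin{itemize}
\item They are \emph{isospectral} if $\sS_n(f)=\sS_n(g)$ for all $n\geq1$.
\item They are \emph{intertwined} if some irreducible surface $Z\subset X\times Y$ dominates both factors and is invariant under $f^a\times g^b$ for some nonzero integers $a,b$.
\end{itemize}
\end{Def}

\subsection{Kummer examples}
We call $f$ a \emph{Kummer example} if a dominant rational map from an abelian surface to $X$ semiconjugates an automorphism of that surface to an iterate of $f$. These are the counterparts of Latt\`es maps. For instance, a hyperbolic matrix in ${\rm SL}_2(\Z)$ acts on the Kummer surface of $E\times E$ for every elliptic curve $E$, and the spectrum does not depend on $E$.

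\subsection{Statement of the main results}
In the following statements, $f$ and $g$ are loxodromic automorphisms of complex projective K3 surfaces, and $f$ is not a Kummer example.

\begin{Thm}\label{main}
If $f$ and $g$ are isospectral, then they are intertwined.
\end{Thm}

This is a special case of the next result, in which the intersection is that of multisets.

\begin{Thm}\label{overlap}
If
\begin{equation}\label{hyp}
\limsup_{n\to\infty}\frac{\#(\sS_n(f)\cap\sS_n(g))}{\max\{\la(f),\la(g)\}^n}>0,
\end{equation}
then $\la(f)=\la(g)$, and $f$ and $g$ are intertwined.
\end{Thm}

\begin{Thm}\label{finite}
\begin{enumerate}[\rm(1)]
\item The number of conjugacy classes of pairs $(Y,g)$ isospectral to $(X,f)$ is bounded by an absolute constant.
\item If $f$ and $g$ are isospectral and have no periodic curves, then an isomorphism $X\to Y$ conjugates $f^a$ to $g^{a}$ or to $g^{-a}$, for some $1\leq a\leq3840$.
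\end{enumerate}
\end{Thm}

\begin{Rem}
The sign in (2) occurs because $f^{-1}$ is isospectral to $f$ when $f$ preserves the holomorphic $2$-form. Intertwined automorphisms need not be isospectral. Proposition \ref{cover} lists finitely many candidates for $g$, and we do not decide which of them are isospectral to $f$.
\end{Rem}

\subsection{Motivations and previous results}
\subsubsection{The multiplier rigidity problem}
McMullen \cite{Mc} proved that the multipliers determine a rational map of $\P^1$ up to finitely many conjugacy classes, apart from flexible Latt\`es maps. Ji and Xie \cite{JX2} proved that a generic rational map is determined uniquely. The description of all isospectral pairs was asked for by Pakovich \cite{Pa}; see \cite{Zh} for results on polynomials.

In dimension two, Cantat and Dujardin discuss the problem for polynomial automorphisms in \cite[\S1.1]{CD1}, and they prove the analogue of McMullen's theorem for H\'enon maps in \cite{CD2}. We know of no earlier result of this kind for K3 surfaces. Theorem \ref{finite} gives finiteness, and Theorem \ref{main} applies to every isospectral pair outside the Kummer case, with no genericity assumption.

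\subsubsection{Galois conjugates of periodic points}
Our method comes from work of Huguin \cite{Hu} and of Ji, Xie and Zhang \cite{JXZ}. An algebraic relation among multipliers survives Galois conjugation, while Galois orbits of periodic points equidistribute. The relation therefore forces periodic orbits to behave like the measure of maximal entropy, and a theorem of Zdunik shows that this happens only for exceptional maps. In \cite{JXZ} this is applied to pairs of periodic points on a product of two systems, to prove that characteristic exponents span an infinite-dimensional $\Q$-vector space. Cantat and Dujardin \cite{CD1} adapted Huguin's argument to H\'enon maps.

These arguments compare \emph{means}. For isospectral maps this would only give the equality of two Lyapunov exponents. The new step here is to compare \emph{variances}.

\subsection{Sketch of the proofs}
Suppose that $f$ and $g$ are defined over a number field. We pair the fixed points $x$ of $f^n$ with the fixed points $y$ of $g^n$ that have the same multiplier. This gives a Galois-invariant probability measure $\nu_n$ on $X\times Y$. Let $R_n$ be the logarithm of the modulus of the unstable eigenvalue. Since $R_n(x)=R_n(y)$,
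$$\Var R_n(x)=\Cov(R_n(x),R_n(y)).$$

In \S\ref{secfluct} we approximate $R_n$ by Birkhoff sums of Lipschitz functions. In \S\ref{seccoup} we show that Birkhoff sums at $x$ and at $y$ have covariance $o(n)$, unless $f$ and $g$ are intertwined. This uses an effective form of Yuan's equidistribution theorem, proved in \S\ref{secequi}, and a bound for the mass that $\nu_n$ gives to a hypersurface.

So if $f$ and $g$ are not intertwined, the expansion cocycle of $f$ has zero asymptotic variance and is a coboundary. In \S\ref{seccob} we show that $f$ is then a Kummer example. This step plays the role of Zdunik's theorem \cite{Zd}. The passage from $\Qb$ to $\C$ is made in \S\ref{secproof}.

\section{Automorphisms of K3 surfaces}
Fix a very ample line bundle $L$, a Ricci-flat K\"ahler form $\omega$, and a nonzero holomorphic $2$-form $\Omega$ on $X$. Since $f^*\Omega$ is $\Omega$ times a root of unity, $|\det Df|=1$ in the metric $\omega$. We write $\la=\la(f)$ and $dd^c=\frac i\pi\partial\bar\partial$. Let $\Per^\circ(f)$ be the set of periodic points that lie on no periodic curve. We use the following known facts; see \cite{Ca2} for a survey.

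\begin{Thm}\label{facts}
Let $f$ be loxodromic.
\begin{enumerate}[\rm(1)]
\item \cite{Ca1,DS} There are nef real classes $\theta^\pm$ with $f^*\theta^\pm=\la^{\pm1}\theta^\pm$, $(\theta^\pm)^2=0$ and $\theta^+\cdot\theta^-=1$. Their orthogonal complement in $H^{1,1}(X,\R)$ is negative definite. Each class $\theta^\pm$ contains a unique positive closed current $T^\pm$, which has H\"older potentials. The measure $\mu=\mu_f=T^+\wedge T^-$ is ergodic and has entropy $\log\la$.
\item \cite{CDp,FT} The Lyapunov exponents $\pm\chi$ of $\mu$ satisfy $\chi\geq\frac12\log\la$, with equality if and only if $f$ is a Kummer example.
\item \cite{Ca1,Kaw} There are at most $19$ irreducible periodic curves. They are smooth, rational and orthogonal to $\theta^\pm$. In particular they contain at most $38$ saddles.
\item \cite{Ca1,Du,IU} The number of saddles fixed by $f^n$ and the number of isolated fixed points of $f^n$ are both $(1+o(1))\la^n$.
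\item \cite{Kaw} If $f$ is defined over $\Qb$, then $\Per^\circ(f)$ is a set of bounded height.
\end{enumerate}
\end{Thm}

By (4), Theorem \ref{overlap} implies Theorem \ref{main}, and \eqref{hyp} forces $\la(f)=\la(g)$. From now on we assume this equality. The letters $C$ and $c$ denote positive constants that depend only on the fixed data and may change from line to line.

The group $\Z^2$ acts on $X\times Y$, with $\gamma=(i,j)$ acting as $f^i\times g^j$. Put $|\gamma|=\max\{|i|,|j|\}$. The degree of a closed subset is the sum of the degrees of its irreducible components in the Segre embedding. We have
$$\deg(V\cap V')\leq\deg V\deg V',\qquad\deg(\gamma V)\leq C^{|\gamma|}\deg V.$$
An irreducible subvariety is \emph{dominant} if it dominates both factors.

\begin{Lem}\label{growth}
Let $W\subsetneq X\times Y$ be dominant, and suppose that $W$ and $\gamma W$ have degree at most $D$, where $D\geq2$. If $\dim W=3$, or if one coordinate of $\gamma$ is zero, then $|\gamma|\leq C\log D$.
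\end{Lem}
\begin{proof}
Let $\gamma=(i,j)$. By symmetry it suffices to bound $|i|$ when $\dim W=3$ or $j=0$. Take a very general point $(x,y)\in W$. If $\dim W=3$, cut $W$ by $X\times\{y\}$. If $\dim W=2$, cut it by the product of $X$ with a hyperplane section through $y$. Projecting to $X$, we get an irreducible curve $\Gamma\ni x$ such that $\Gamma$ and $f^i(\Gamma)$ have degree at most $CD$. Since $x$ is very general, $\Gamma$ is nef.

Put $a_\pm=\theta^\pm\cdot\Gamma$. The class $\theta^++\theta^-$ has positive square, so the Hodge index theorem gives
$$c(a_+\la^k+a_-\la^{-k})\leq L\cdot f^k(\Gamma)\leq C(a_+\la^k+a_-\la^{-k})\qquad(k\in\Z).$$
The middle term is at least $1$ for all $k$, so $a_+a_-\geq c$. Taking $k=0$ and $k=i$, we get $\la^{|i|}\leq CD^2$.
\end{proof}

\section{An effective equidistribution theorem}\label{secequi}
In \S\S\ref{secequi}--\ref{secfluct}, the surfaces, their projective embeddings and the automorphisms are defined over a number field $K\subset\C$ containing $\sqrt{-1}$. We write $O(z)$ for the $\Gal(\Qb/K)$-orbit of a point $z$. For a Lipschitz function $u$, let $\|u\|$ be the sum of its supremum norm and its Lipschitz constant.

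The next theorem makes Yuan's theorem \cite{Yu} effective in our setting. Yap \cite{Yap} proved such a statement for polarized endomorphisms, and we follow his plan of constructing a small section by means of Bergman kernels. The local estimate is a quantitative form of Berman's \cite{Be}.

\begin{Thm}\label{equi}
Let $(V,\mu_V,P)$ be either $(X,\mu_f,\Per^\circ(f))$ or
$$(X\times Y,\ \mu_f\otimes\mu_g,\ \Per^\circ(f)\times\Per^\circ(g)).$$
For every real function $u$ with $\|u\|\leq1$ and every $0<\ep\leq1/2$, there is a hypersurface $H\subset V$, defined over $K$ and of degree at most $\ep^{-C}$, such that
$$\Big|\frac1{\#O(z)}\sum_{z'\in O(z)}u(z')-\int u\,d\mu_V\Big|\leq\ep\qquad\text{for all }z\in P\setminus H.$$
\end{Thm}
\begin{proof}
We may smooth $u$, replace $\ep$ by a power, and treat $u$ and $-u$ separately. So it suffices to assume that $\|u\|_{C^3}\leq1$ and $\ep$ is small, and to prove that the average is at least $\bar u-C\ep$, where $\bar u=\int u\,d\mu_V$. Put $k=\dim V$, and let $\omega$ also denote the product K\"ahler form.

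\emph{Step 1: a projective embedding.} Choose $m$ with $\la^m\asymp\ep^{-2}$. Embed $X$ by $(f^m,f^{-m})$ and $Y$ by $(g^m,g^{-m})$, and compose with the Segre map. This gives an embedding $\iota$ of $V$ in a fixed projective space. By Theorem \ref{facts}(5), the height of $\iota(P)$ is bounded independently of $m$. Let $\alpha$ be the pullback of the Fubini--Study form and let $\Delta=\int\alpha^k$.

Let $\omega_L$ be the Fubini--Study form on $X$. Its class is a positive multiple of $\theta^\pm$ plus a class whose orbit under $(f^{\pm1})^*$ is bounded. Iterating the $dd^c$-lemma gives
$$\la^{-m}(f^{\pm m})^*\omega_L=c_\pm T^\pm+\la^{-m}(\beta_m+dd^cv_m),$$
where $\beta_m$ is a smooth form with $\|\beta_m\|_\infty\leq C$, and $\|v_m\|_\infty\leq Cm$. Since $T^\pm\wedge T^\pm=0$, integration by parts gives
\begin{equation}\label{alpha}
\Delta\asymp\la^{mk},\qquad\int\alpha^{k-j}\wedge\omega^j\leq C\la^{m(k-j)},\qquad\Big|\frac1\Delta\int u\,\alpha^k-\bar u\Big|\leq C\ep.
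\end{equation}

Let $E$ be the space of restrictions to $\iota(V)$ of forms of degree $N$, and let $J=\dim E$. Projecting $\iota(V)$ birationally onto a hypersurface of degree $\Delta$ in $\P^{k+1}$ shows that $J\geq\Delta(N-\Delta)^k/k!$. We take $N=\lceil\ep^{-C_0}\rceil$ with $C_0$ a large constant. Then $J\geq(1-\ep)\Delta N^k/k!$.

\emph{Step 2: the Bergman function.} Put $\kappa=\ep\la^m\asymp\ep^{-1}$ and $\tau=c\kappa$, with $c$ so small that $\pm\tau\,dd^cu\leq\kappa\omega/2$. For $0\leq t\leq\tau$ put
$$\alpha_t=\alpha+t\,dd^cu+\kappa\omega\geq\kappa\omega/2.$$
Give $s\in E$ the pointwise norm $|s|_t=|s|_{FS}\,e^{-Ntu}$ and the $L^2$ norm $\|s\|_t$ with respect to $\omega^k$. Let $B_t=\sup_s|s|_t^2/\|s\|_t^2$, so that $\int B_t\,\omega^k=J$. We claim that
\begin{equation}\label{berg}
B_t\,\omega^k\leq(1+C\ep)\frac{N^k}{k!}\alpha_t^k.
\end{equation}

Take coordinates $z$ centered at the point considered. Write $|s|_t=|F|e^{-N\psi}$ with $F$ holomorphic. The $C^3$ norm of $\psi$ on a ball of radius $\ep^C$ is at most $\ep^{-C}$. After absorbing a holomorphic quadratic polynomial into $F$, we have $\psi\leq Q+\ep^{-C}|z|^3$, where $Q$ is the positive Hermitian form with $dd^cQ=\alpha_t(0)$. On $\{Q<N^{-3/4}\}$ we have $N\ep^{-C}|z|^3\leq C\ep^{-C}N^{-1/8}\leq\ep$, if $C_0$ is large. By circular symmetry,
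$$\int_{Q<N^{-3/4}}|F|^2e^{-2NQ}\geq|F(0)|^2\int_{Q<N^{-3/4}}e^{-2NQ}.$$
The last integral is at least $1-\ep$ times the full Gaussian integral, and evaluating the latter gives \eqref{berg}.

By \eqref{alpha}, the measure $\alpha_t^k-\alpha^k$ has total variation at most $C\ep\Delta$. By \eqref{berg}, the probability measure $B_t\omega^k/J$ is bounded above by $(1+C\ep)\alpha_t^k/\Delta$. It is therefore within $C\ep$ of $\alpha^k/\Delta$ in total variation, and
$$\int uB_t\,\omega^k\geq J(\bar u-C\ep).$$

\emph{Step 3: a small section.} Choose a basis $s_1,\dots,s_J$ of $E$ made of monomials, and let $G_t$ be its Gram matrix for $\|\cdot\|_t$. Since $\frac d{dt}\log\det G_t=-2N\int uB_t\,\omega^k$,
$$\det G_\tau\leq e^{-2NJ\tau(\bar u-C\ep)}\det G_0.$$
So the ball of radius $re^{-N\tau(\bar u-C\ep)}$ for $\|\cdot\|_\tau$ has at least the volume of the ball of radius $r$ for $\|\cdot\|_0$. The latter contains all $\sum c_is_i$ with $|c_i|\leq cr/J$, because $|s_i|_{FS}\leq1$.

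Minkowski's theorem now gives a nonzero section $s=\sum c_is_i$, with $c_i\in\mathcal O_K$, such that $\|s\|_\tau\leq CJe^{-N\tau(\bar u-C\ep)}$ at the given complex place and $|c_i|\leq CJ$ at the other complex places. By \eqref{berg}, at the given place
$$\log|s|_{FS}\leq N\tau(u-\bar u+C\ep)+C\log N.$$
At the other complex places $\log|s|_{FS}\leq C\log N$, and at the finite places the norm of $s$ is at most $1$.

Let $H$ be the divisor of $s$. It has degree at most $CN\la^m\leq\ep^{-C}$. For $z\in P\setminus H$, compute the height of $\iota(z)$ using $s$. Since this height is bounded, the average of $\tau(u-\bar u+C\ep)$ over $O(z)$ is at least $-C$. As $\tau\asymp\ep^{-1}$, the theorem follows.
\end{proof}

\section{Galois-invariant couplings}\label{seccoup}
Fix a constant $A>0$.

\begin{Def}
A probability measure on $X$ is \emph{regular of level $n$} if it is supported on points of $\Per^\circ(f)$ fixed by $f^n$, is invariant under $f$ and $\Gal(\Qb/K)$, and has atoms of mass at most $A\la^{-n}$. A \emph{coupling of level $n$} is a probability measure on $X\times Y$ that is invariant under $\Z^2$ and $\Gal(\Qb/K)$ and whose marginals are regular of level $n$.
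\end{Def}

Throughout this section $n$ is large.

\subsection{The mass of a subvariety}
\begin{Lem}\label{thin}
A regular measure of level $n$ gives mass at most $CD\la^{-n/2}$ to a curve of degree $D$. The same bound holds for a coupling of level $n$ and a closed subset of degree $D$ with no dominant component.
\end{Lem}
\begin{proof}
Write $n=a+b$ with $|a-b|\leq1$. The fixed locus of $f^n$ is $\{f^a=f^{-b}\}$, so it is cut out by sections of $(f^a)^*L\otimes(f^{-b})^*L$. An irreducible curve of degree $D$ that is not fixed pointwise thus contains at most $CD\la^{n/2}$ fixed points. A curve that is fixed pointwise has no mass. The second assertion follows by projecting each component to a factor that it does not dominate.
\end{proof}

\begin{Prop}\label{count}
\begin{enumerate}[\rm(1)]
\item Let $\nu$ be a coupling of level $n$ and $H$ a hypersurface of degree at most $D$, where $2\leq D\leq e^{\sqrt n}$. Then $\nu(H)\leq C(\log D)^2/n$.
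\item If $f$ and $g$ are not intertwined, then $n\,\nu_n(H)\to0$ for every fixed hypersurface $H$ and all couplings $\nu_n$ of levels $n\to\infty$.
\end{enumerate}
\end{Prop}
\begin{proof}
By Lemma \ref{thin}, non-dominant components can be discarded in all that follows.

\emph{Step 1: surfaces.} Let $V$ be a union of dominant surfaces of total degree at most $D$, where $2\leq D\leq\exp(n^{3/4})$. By Lemma \ref{growth}, there is an integer $R\asymp\log D$ such that $V\cap(i,0)V$ has dimension at most $1$ for $|i|\geq R$. If moreover $|i|\leq cn$, this intersection has degree at most $\la^{n/4}$, hence mass at most $C\la^{-n/4}$. The translates $(lR,0)V$ with $0\leq lR\leq cn$ are thus disjoint up to sets of exponentially small mass. Therefore
\begin{equation}\label{surf}
\nu(V)\leq C(\log D)/n.
\end{equation}

\emph{Step 2: hypersurfaces.} By Lemma \ref{growth}, there is $R\asymp\log D$ such that $\dim(H\cap\gamma H)\leq2$ for $|\gamma|>R$. For $r\geq R$, let $H_r$ be the set of $z\in H$ such that $\gamma z\notin H$ whenever $R<|\gamma|\leq r$. Thus $H_R=H$.

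If a point lies in $\gamma H_r$ and in $\gamma'H_r$, with $|\gamma|,|\gamma'|\leq r/2$, then $|\gamma-\gamma'|\leq R$. So these translates of $H_r$ overlap with multiplicity at most $CR^2$, and $\nu(H_r)\leq CR^2/r^2$.

The translates of $H_r\setminus H_{2r}$ by $|\gamma|\leq r/2$ all lie in the set
$$\bigcup_{|\gamma|\leq r/2}\ \bigcup_{R<|\gamma'|\leq2r}\gamma(H\cap\gamma'H),$$
which has dimension at most $2$ and degree at most $C^r$. For $r\leq n^{2/3}$, its mass is at most $Cr/n$ by \eqref{surf}. The multiplicity bound then gives $\nu(H_r\setminus H_{2r})\leq CR^2/(rn)$. Summing over dyadic scales up to $n^{2/3}$, we obtain
\begin{equation}\label{shell}
\nu(H_r)\leq CR^2\Big(\frac1{rn}+n^{-4/3}\Big)\qquad(R\leq r\leq n^{2/3}).
\end{equation}
The case $r=R$ proves (1).

\emph{Step 3: proof of (2).} Fix $r$. The set $H\setminus H_r$ lies in a closed set of dimension at most $2$ that does not depend on $n$. Let $V$ be the union of its dominant components. Each of them has trivial stabilizer in $\Z^2$: an element $(a,b)$ with $ab\neq0$ is excluded by hypothesis, and a nonzero element with $ab=0$ is excluded by Lemma \ref{growth}. Hence $\dim(V\cap\gamma V)\leq1$ for all $\gamma$ outside a finite set.

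As in Step 1, we find at least $c'n^2$ translates of $V$ that are disjoint up to exponentially small mass, where $c'>0$ depends on $V$. So $\nu_n(V)=O(n^{-2})$. By \eqref{shell}, $\limsup n\nu_n(H)\leq CR^2/r$, and $r$ is arbitrary.
\end{proof}

\subsection{Decorrelation}
Write $S_nu=\sum_{i=0}^{n-1}u\circ f^i$, and likewise on $Y$.

\begin{Prop}\label{decor}
Let $u$ and $v$ be real Lipschitz functions.
\begin{enumerate}[\rm(1)]
\item If $\nu$ is regular of level $n$, then $|\int u\,d\nu-\int u\,d\mu|\leq C\|u\|e^{-cn}$.
\item If $\nu$ is regular of level $n$ and $|j|\leq n/2$, then
$$|\Cov_\nu(u,v\circ f^j)|\leq C\|u\|\|v\|e^{-c|j|}.$$
\item If $f$ and $g$ are not intertwined and $\nu_n$ are couplings of levels $n\to\infty$, then $\Cov_{\nu_n}(S_nu(x),S_nv(y))=o(n)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Assertion (1) follows from Theorem \ref{equi} with $\ep=e^{-cn}$ and Lemma \ref{thin}. For the rest, we normalize $u$ and $v$ so that they have mean zero for the measures of maximal entropy and $\|u\otimes v\|\leq1$.

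(2) We may assume that $|j|$ is large. Apply Theorem \ref{equi} to $u\otimes v$ on $X\times X$, with $g=f$ and $\ep=e^{-c|j|}$. Let $H$ be the resulting hypersurface and $D=\ep^{-C}$ the bound for its degree.

Suppose that the graph of $f^j$ lies in a component $Z$ of $H$. Then $Z$ is dominant. The graph is invariant under every $(i,i)$, and $(i,i)Z\neq Z$ for $i\neq0$ by Lemma \ref{growth}. So the graph is a component of $Z\cap(1,1)Z$, and its degree is at most $CD^2$. But its degree is at least $c\la^{|j|}$. This is impossible if the constant in the definition of $\ep$ is small.

So $\{x:(x,f^jx)\in H\}$ is a curve, possibly empty. Its image under $f^{\lfloor j/2\rfloor}$ has degree at most $CD\la^{|j|/2}$, hence mass at most $CD\la^{-n/4}$. The image of $\nu$ under $x\mapsto(x,f^jx)$ is Galois-invariant, so
$$\Big|\int u\cdot v\circ f^j\,d\nu\Big|\leq\ep+CD\la^{-n/4}.$$
Together with (1), this proves (2).

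(3) By $\Z^2$-invariance and (1), the covariance is $n^2\int u\otimes v\,d\nu_n+o(1)$. Let $H^{(k)}$ be the hypersurface given by Theorem \ref{equi} for $u\otimes v$ and $\ep=2^{-k}$. Fix $k_0$ and put $k_1=\lceil2\log_2n\rceil$. Partition the support of $\nu_n$ into Galois-invariant sets: one disjoint from $H^{(k_1)}$, one contained in $H^{(k_0)}$, and one contained in $H^{(k)}\setminus H^{(k-1)}$ for each $k_0<k\leq k_1$. Proposition \ref{count}(1) gives
$$n\Big|\int u\otimes v\,d\nu_n\Big|\leq\frac1n+n\,\nu_n(H^{(k_0)})+C\sum_{k>k_0}k^22^{-k}.$$
Let $n\to\infty$, using Proposition \ref{count}(2), and then let $k_0\to\infty$.
\end{proof}

\section{Fluctuations of the multipliers}\label{secfluct}
We assume here that regular measures exist for infinitely many levels. Then Proposition \ref{decor}(2) also holds for $\mu$ and all $j$, by passing to the limit.

Let $b\geq2$ be a bound for $\|Df^{\pm1}\|$. Define
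$$W_m(x)=Df^m(f^{-m}x),\qquad\varphi_m(x)=\log\frac{\|Df(x)W_m(x)\|}{\|W_m(x)\|}.$$
Then $|\varphi_m|\leq\log b$ and $\|\varphi_m\|\leq C^m$. Let $e_m(x)\in T_xX$ be a unit vector along the major axis of the image of the unit ball under $W_m(x)$.

We measure the distance between complex lines by the sine of their angle. For unit vectors $v,v'$ and a linear map $B$ with $|\det B|=1$, the singular value decomposition gives
\begin{equation}\label{lin}
\begin{gathered}
\dist(W_mv,e_m)\leq\frac1{\|W_m\|\,\|W_mv\|},\qquad\dist(Bv,Bv')=\frac{\dist(v,v')}{\|Bv\|\,\|Bv'\|},\\
0\leq\frac{\|BW_m\|}{\|W_m\|}-\|Be_m\|\leq\frac{\|B\|}{\|W_m\|^2}.
\end{gathered}
\end{equation}
Since $W_{m+1}(x)=W_m(x)Df(f^{-m-1}x)$, it follows that
\begin{equation}\label{step}
|\varphi_{m+1}-\varphi_m|\leq C\|W_m\|^{-2}.
\end{equation}
By Oseledets' theorem, $\varphi_m$ converges $\mu$-almost everywhere to $\varphi=\log\|Df|_{E^u}\|$, and $\int\varphi\,d\mu=\chi$.

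\subsection{Large deviations}
The next lemma is a quantitative form of the area estimates of \cite{BLS,Du}. See \cite{DDK} for quantitative results on H\'enon maps. Fix an integer $q$ with $\la^{q/4}\geq b^4$.

\begin{Lem}\label{ldt}
The sets
$$\mathcal B_m=\{\|W_m\|<\tfrac12\la^{m/4}\},\qquad\mathcal B'_\ell=\{\|Df^\ell W_{q\ell}\|<5\|W_{q\ell}\|\}$$
have $\mu$-measure at most $Ce^{-cm}$ and $Ce^{-c\ell}$ respectively. The same bounds hold for a regular measure of level $n$, provided that $m\leq\sqrt n$ and $q\ell\leq\sqrt n$.
\end{Lem}
\begin{proof}
Let $\Gamma$ be a smooth hyperplane section, and let $\sigma$ be the measure $T^+|_\Gamma$ normalized to mass $1$. The currents $\la^{-N}[f^N\Gamma]$ converge to a multiple of $T^-$, so $f^N_*\sigma\to\mu$.

Define $h_j$ on $\Gamma$ by $(f^j)^*\omega=h_j\omega$. Then $\int_\Gamma h_j\omega\leq C\la^j$. The curvature of a holomorphic subbundle is bounded above by that of the ambient bundle, so $dd^c\log h_j\geq-C(h_j+1)\omega$. This measure has integral zero, so its total variation is at most $C\la^j$.

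For $N\geq m$ put
$$v=\log(\la^{m/2}h_{N-m}/h_N),\qquad\zeta=\max\{v+1,0\}-\max\{v,0\}.$$
Then $0\leq\zeta\leq1$, and $dd^c\zeta$ has total variation at most $C\la^N$. Also $\zeta=1$ on $\{v\geq0\}$, and $\zeta h_N\leq e\la^{m/2}h_{N-m}$.

By H\"older continuity, there is $\beta>0$ such that for each small $\delta$ we can write $T^+=\eta+dd^cG$, with $\eta$ smooth, $\eta\leq C\delta^{-2}\omega$ and $|G|\leq C\delta^\beta$. Integrating by parts,
$$\int\zeta\,d\sigma=C\la^{-N}\int_\Gamma\zeta\,(f^N)^*T^+\leq C(\delta^{-2}\la^{-m/2}+\delta^\beta).$$
Choosing $\delta=\la^{-m/8}$ gives
\begin{equation}\label{curve}
\sigma\{h_N\leq\la^{m/2}h_{N-m}\}\leq Ce^{-cm}.
\end{equation}

If $h_N(z)>\la^{m/2}h_{N-m}(z)$, then $\|W_m\|\geq\la^{m/4}$ at $f^N(z)$. Suppose in addition that $m=q\ell$ and $h_{N+\ell}(z)>\la^{\ell/2}h_N(z)$. By \eqref{lin}, the tangent line of $f^N\Gamma$ at $f^N(z)$ is within $\la^{-m/2}$ of $e_m$. Hence $\|Df^\ell W_m\|\geq10\|W_m\|$ at that point, for large $\ell$.

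Let $N\to\infty$ in \eqref{curve}. The open sets $\{\|W_m\|<\la^{m/4}\}$ and $\{\|Df^\ell W_{q\ell}\|<10\|W_{q\ell}\|\}$ then satisfy the required bounds for $\mu$. There are cutoff functions supported in these sets and equal to $1$ on $\mathcal B_m$ and $\mathcal B'_\ell$, with Lipschitz constants $C^m$ and $C^{q\ell}$. Proposition \ref{decor}(1) gives the last assertion.
\end{proof}

\subsection{Approximation by Birkhoff sums}
For a fixed point $x$ of $f^n$, let $R_n(x)$ be the logarithm of the spectral radius of $Df^n(x)$. We write $\sd$ for the standard deviation.

\begin{Prop}\label{approx}
Fix $m$. If $n$ is large and $\nu$ is regular of level $n$, then
$$\sd_\nu(S_n\varphi_m)\leq C\sqrt n,\qquad\sd_\nu(R_n-S_n\varphi_m)\leq Ce^{-cm}\sqrt n.$$
Moreover, for all $N$ and $j$,
$$\sd_\mu(S_N\varphi-S_N\varphi_m)\leq Ce^{-cm}\sqrt N,\qquad|\Cov_\mu(\varphi,\varphi\circ f^j)|\leq Ce^{-c|j|}.$$
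The constants do not depend on $m$.
\end{Prop}
\begin{proof}
Put $\delta_k=\varphi_{k+1}-\varphi_k$. By \eqref{step} and Lemma \ref{ldt}, $\|\delta_k\|_{L^2(\nu)}\leq Ce^{-ck}$ for $k\leq\sqrt n$. With Proposition \ref{decor}(2), this gives
$$\frac1n\Var_\nu(S_n\delta_k)\leq\sum_{|j|\leq n/2}\min\{Ce^{-ck},C^ke^{-c|j|}\}\leq Ce^{-c'k}.$$
The same computation holds for $\mu$ and all $k$. Summing over $k$ proves the first and third estimates. For the fourth, replace $\varphi$ by $\varphi_k$, with $k$ a small multiple of $|j|$.

For the second estimate, it now suffices to show that $R_n-S_n\varphi_M\to0$ in $L^2(\nu)$, where $\ell=\lceil n^{1/3}\rceil$ and $M=q\ell$. The cycles that meet $\mathcal B_M\cup\mathcal B'_\ell$ have total mass at most $Cne^{-c\ell}$, and both functions are $O(n)$. So consider a cycle that avoids these sets. We use an invariant cone argument, as in the avalanche principle of \cite{GS}.

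At each point $x$ of the cycle, \eqref{lin} gives $\|Df^\ell e_M(x)\|\geq4$. We have
$$Df^\ell(x)W_M(x)=W_M(f^\ell x)Df^\ell(f^{-M}x).$$
So $Df^\ell e_M(x)$ is proportional to $W_M(f^\ell x)v$, for a unit vector $v$ with $\|W_M(f^\ell x)v\|\geq b^{-\ell}$. By \eqref{lin},
$$\dist(Df^\ell e_M(x),e_M(f^\ell x))\leq2b^\ell\la^{-M/4}\leq2b^{-3\ell}.$$

Let $U_x$ be the closed disc of radius $b^{-2\ell}$ about $e_M(x)$ in $\P(T_xX)$. Vectors in $U_x$ are expanded by $Df^\ell$ by a factor at least $2$. By \eqref{lin} again, $Df^\ell U_x\subset U_{f^\ell x}$. Hence $U_x$ contains an expanded eigenline of $Df^{n\ell}$, which is the unstable line $E^u(x)$. Therefore
$$\big|\varphi_M(x)-\log\|Df|_{E^u(x)}\|\big|\leq Cb^{-2\ell}.$$
Summing along the cycle gives $|R_n-S_n\varphi_M|\leq Cnb^{-2\ell}$.
\end{proof}

\section{Coboundaries and Kummer examples}\label{seccob}
This section uses no arithmetic.

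\begin{Thm}\label{cob}
If $\varphi-\chi=h\circ f-h$ holds $\mu$-almost everywhere for a measurable function $h$, then $f$ is a Kummer example.
\end{Thm}

We show that one of the two invariant laminations of a horseshoe is holomorphic. This yields a meromorphic linearization $\C^2\dashrightarrow X$, whose order of growth we compute in two ways. The expansion along orbits that pass close to a saddle is in the spirit of \cite{EvS,JX1,CD1}.

\subsection{A horseshoe}
We use the coding theorem of Ben Ovadia \cite{BO}; see also \cite{BCS}. It provides a locally compact countable Markov shift $\Sigma$ and a H\"older equivariant map $\pi:\Sigma\to X$ with the following properties.
\begin{itemize}
\item The map $\pi$ is finite-to-one on the sequences in which some symbol recurs infinitely often in the past and some symbol recurs infinitely often in the future.
\item The measure $\mu$ lifts to an ergodic measure $\hat\mu$ of the same entropy.
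\item The Oseledets splitting extends to an invariant splitting $E^u\oplus E^s$ that is H\"older on $\Sigma$.
\end{itemize}
Replace $\Sigma$ by the irreducible component that carries $\hat\mu$. Finite-to-one maps preserve entropy, so $\hat\mu$ has maximal entropy. By Gurevich's theorem \cite{Gu}, it is a Markov measure with full support.

We claim that $h\circ\pi$ has a continuous version. Take a compact set of measure $>1/2$ on which it is continuous. Two typical sequences with the same future visit this set simultaneously infinitely often. The difference of the values of $h$ at these sequences is therefore the convergent sum of the differences of $\varphi$ along their forward orbits. The same holds for the past, and $\hat\mu$ is a product measure on each cylinder. This proves the claim. By full support, the coboundary equation holds on all of $\Sigma$.

Since $\Sigma$ has positive entropy and $\pi$ is finite-to-one, we can choose a periodic sequence and a sequence homoclinic to it with distinct images. Take long blocks of equal length from these two sequences. Then $\pi$ is injective on the concatenations of the two blocks. We obtain an iterate $F=f^k$, which we take with $F^*\Omega=\Omega$, and a compact set $\Lambda$ on which $F$ is conjugate to a full shift.

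Put $\varrho=e^{k\chi}$. The continuous norm $|v|_*=e^{-h}\|v\|$ on $E^u|_\Lambda$ satisfies $|DFv|_*=\varrho|v|_*$. Define a norm on $E^s$ by $|\Omega(v,v')|=|v|_*|v'|_*$. It is contracted by the factor $\varrho^{-1}$, so $\Lambda$ is hyperbolic. There are two cases.
\begin{enumerate}[(I)]
\item Some periodic point $p\in\Lambda$ has an unstable eigenvalue whose square is not real.
\item All these squares are real. Then the fourth power of the unstable eigenvalue at a point of period $j$ is $\varrho^{4j}$. Liv\v sic's theorem gives a continuous nonvanishing quartic form $Q$ on $E^u$ with $Q(DFv)=\varrho^4Q(v)$. Define $Q$ on $E^s$ by $\Omega(v,v')^4=Q(v)Q(v')$, and let $p\in\Lambda$ be any periodic point.
\end{enumerate}
Replace $F$ by the first iterate that fixes $p$, and $\varrho$ by the corresponding power. Label the symbols so that $p$ is the zero sequence. Let $a$ be the unstable eigenvalue at $p$, so $|a|=\varrho$.

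Each unstable manifold of $\Lambda$ has a parametrization $\xi:\C\to W^u(z)$ with $\xi(0)=z$, unique up to scaling. The map $F$ is linear in these parametrizations, and those with $|\xi'(0)|_*=1$ form a compact family; see \cite{BLS}. If $\xi(u)\in\Lambda$, then $|\xi'(u)|_*=|\xi'(0)|_*$. Indeed, the ratio is unchanged by $F^{-n}$ and tends to $1$ by continuity. For the same reason, $Q(\xi'(u))=Q(\xi'(0))$ in case (II). The same holds for stable manifolds.

\subsection{Straightening a lamination}
\begin{Lem}\label{straight}
After replacing $F$ by $F^{-1}$ if necessary, there are coordinates $(s,t)$ at $p$ in which $\Omega=ds\wedge dt$, $F(s,t)=(as,t/a)$, and the local unstable manifolds of all points of $\Lambda$ near $p$ are horizontal.
\end{Lem}
\begin{proof}
We use Moser's normal form \cite{Mo}, whose proof by majorants needs only $|a|\neq1$ and applies to complex coefficients. It gives holomorphic coordinates with $\Omega=ds\wedge dt$ and
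$$F(s,t)=(ae^{l(w)}s,\ a^{-1}e^{-l(w)}t),\qquad w=st,\qquad l(w)=l_1w+l_2w^2+\cdots.$$

Fix a large $k_0$. Let $\sX$ be the set of points of $\Lambda\setminus\{p\}$ whose symbols vanish at all indices $\geq-k_0$. Let $\sY$ be the set of those whose symbols vanish at all indices $\leq k_0$. Near $x=(0,t_x)\in\sX$, the unstable manifold of $x$ has an equation $t=t_xe^{P_x(w)}$. Near $y=(s_y,0)\in\sY$, the stable manifold of $y$ has an equation $s=s_ye^{P_y(w)}$. Here $P_x$ and $P_y$ are holomorphic and vanish at $0$.

Let $z_n\in\Lambda$ be coded by the past of $x$, a block of zeros, and then the future of $y$, so that $z_n\to x$ and $F^nz_n\to y$. Its coordinate $w_n$ satisfies
\begin{equation}\label{wn}
a^nw_n=s_yt_x\exp\big(P_x(w_n)+P_y(w_n)-nl(w_n)\big).
\end{equation}
In particular $w_n=s_yt_xa^{-n}(1+O(n|a|^{-n}))$.

In the coordinates $\tau=\log s$ and $w$, we have $\Omega=d\tau\wedge dw$. At $F^nz_n$, the unstable and stable lines have slopes
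\begin{equation}\label{slopes}
\frac{d\tau}{dw}=\frac1{w_n}-P_x'(w_n)+nl'(w_n)\qquad\text{and}\qquad\frac{d\tau}{dw}=P_y'(w_n).
\end{equation}
Let $\xi$ and $\eta$ parametrize the unstable manifold of $x$ and the stable manifold of $y$. By \eqref{wn} and \eqref{slopes}, the value of $\Omega(DF^n\xi',\eta')$ at $F^nz_n$ is a constant times $a^ne^{\mathcal E_n}$, where
$$\mathcal E_n=\Big[A_x(w)+A_y(w)+nl(w)+\log\big(1-wP_x'(w)-wP_y'(w)+nwl'(w)\big)\Big]_{w=w_n}.$$
The holomorphic germs $A_x$ and $A_y$ vanish at $0$ and depend only on $x$ and on $y$ respectively. Explicitly, $A_x+P_x$ is the logarithm of $dw(\xi')$, normalized to vanish at $0$, and similarly for $y$.

The modulus of $\Omega(DF^n\xi',\eta')$ is a constant times $|a|^n$, and $\mathcal E_n\to0$. So ${\rm Re}\,\mathcal E_n=0$. In case (II), the form $Q$ gives $\mathcal E_n=0$ for large $n$.

If $\vartheta\notin\pi\Z$ and ${\rm Re}((nB+B')e^{-in\vartheta})\to0$, then $B=B'=0$. In case (I) this applies to $\vartheta=\arg a$ and to $\vartheta=2\arg a$. Now
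$$\mathcal E_n=(2nl_1+c_1)w_n+O(n^2|w_n|^2),$$
with $c_1$ independent of $n$. In both cases we get $l_1=c_1=0$. Then
$$\mathcal E_n=(3nl_2+c_2)w_n^2+O(n|w_n|^3),$$
and we get $c_2=0$. The coefficient $c_2$ is the sum of a function of $x$, a function of $y$, and $-P_x'(0)P_y'(0)$. Hence
$$(P_x'(0)-P_{x'}'(0))(P_y'(0)-P_{y'}'(0))=0\qquad(x,x'\in\sX,\ y,y'\in\sY).$$

After exchanging $F$ and $F^{-1}$ if necessary, $P_x'(0)$ is a constant $c_0$ on $\sX$. This says that $E^u|_\sX$ is the restriction of the holomorphic line field $dt=c_0t^2ds$ along $\{s=0\}$.

Choose $y\in\sY$ with finitely many nonzero symbols, and pull this line field back by a large iterate of $F$. We get a holomorphic line field $dw=\psi(w)d\tau$ along the stable manifold of $y$, near $y$. It agrees with $E^u$ at $F^nz_n$, for every $x\in\sX$ and all large $n$. By \eqref{slopes}, $\psi\not\equiv0$ and
$$nl'(w_n)=P_x'(w_n)-\frac1{w_n}+\frac1{\psi(w_n)}.$$
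If $l'\not\equiv0$, some meromorphic germ takes the value $n$ at $w_n$. This is impossible because $|w_n|\asymp|a|^{-n}$. So $l=0$, and $P_x$ is a function $P$ that does not depend on $x$.

The coordinates $(se^{P(w)},te^{-P(w)})$ preserve the expressions of $F$ and $\Omega$, and they make the unstable manifolds of $\sX$ horizontal. Every point of $\Lambda$ near $p$ lies on the local unstable manifold of a point of $\sX\cup\{p\}$, so the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{cob}}
The statement is symmetric in $f$ and $f^{-1}$. Let $\Phi:D_r\times D_r\to X$ be the chart of Lemma \ref{straight}, where $D_r=\{z\in\C:|z|<r\}$ and $r$ is small. Put $\delta=(\log\la)/\chi$, so that $F^*T^\pm=|a|^{\pm\delta}T^\pm$. By Theorem \ref{facts}(2), it suffices to prove that $\delta\geq2$.

\emph{Step 1: extension along leaves.} Fix a large $j$. Consider the points $\Phi(0,t)\in\Lambda$ with zero future whose past is a concatenation of the blocks $0^{2j+1}$ and $0^j10^j$. Let $E$ be the set of their coordinates $t$. It is a Cantor set. Two points whose codes differ at the index $-i$ are at distance at least $cC^{-i}$. So $E$ has positive Hausdorff dimension and is not polar.

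Let $t_0\in E$, and let $N$ be a large multiple of $2j+1$. For $t\in E$ near $t_0$, the map $F^{-N}$ sends the horizontal disc at height $t$ into a horizontal disc, close to $p$. Since $t_0$ is not isolated in $E$, the second coordinate of $\Phi^{-1}F^{-N}\Phi$ does not depend on $s$ for $t$ near $t_0$. As this map preserves $ds\wedge dt$, it has the form
$$(s,t)\mapsto\big(s/\phi'(t)+\phi_1(t),\ \phi(t)\big),\qquad|\phi'(t_0)|\asymp|a|^N.$$
The formula $\Phi(s,t)=F^N\Phi(s/\phi'(t)+\phi_1(t),\phi(t))$ extends $\Phi$ to $|s|<c|a|^N$, for $t$ near $t_0$.

Thus $\Phi$ is holomorphic on a complete Hartogs domain $\mathcal D$ over $D_r$ that contains $\C\times E$. The same formula shows that
\begin{equation}\label{mass}
\int_{D_{c|a|^N}\times\{t\}}\Phi^*T^\pm\leq C|a|^{\pm\delta N}\qquad(t\in E).
\end{equation}

\emph{Step 2: extension to $\C^2$.} Let $\sum c_i(t)s^i$ be holomorphic on $\mathcal D$. The subharmonic functions $\frac1i\log|c_i|$ are locally bounded above and tend to $-\infty$ on the non-polar set $E$. By Hartogs' lemma, they tend to $-\infty$ locally uniformly. So the function extends to $\C\times D_r$.

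Every meromorphic function on a domain of $\C^2$ is a quotient of holomorphic functions \cite{KS}. Hence $\Phi$ extends meromorphically to $\C\times D_r$. The relation $F\circ\Phi(s,t)=\Phi(as,t/a)$ then extends it to $\C^2$, and $\Phi^*\Omega=ds\wedge dt$ everywhere.

\emph{Step 3: an upper bound for the growth.} Write $\Phi^*T^\pm=dd^cu^\pm$, with $u^\pm$ plurisubharmonic on $\C^2$ and $u^\pm(0)=0$. Let $v^\pm(s,t)$ be the mean of $u^\pm(e^{i\vartheta}s,t)$ over $\vartheta$. By \eqref{mass} and Jensen's formula, for $t\in E$ we have
$$v^+(s,t)\leq C(1+|s|^\delta),\qquad v^-(s,t)=v^-(0,t).$$

We propagate these bounds by an argument of Lelong \cite{LG}. Fix $R$ with $E\subset D_R$. For large $M$, the function
$$\psi^\pm(t)=-\log\sup\{\rho:v^\pm(\rho,t)<M\}$$
is negative on $D_R$. It is subharmonic or identically $-\infty$ there, because the Hartogs domain $\{v^\pm<M\}$ is pseudoconvex.

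We have $\psi^-=-\infty$ on $E$, hence on $D_R$. So $v^-$ is bounded above in $s$, and therefore independent of $s$.

We have $\psi^+\leq-\delta^{-1}\log(M/2C)$ on $E$. Compare $\psi^+$ with the Green function of $E$ with pole at infinity. Given $\ep>0$, for $R$ large enough the maximum principle gives
$$\psi^+\leq-(1-\ep)\delta^{-1}\log(M/2C)\qquad\text{on }|t|\leq1.$$
It follows that $v^+(s,t)\leq C_\ep|s|^{\delta+\ep}$ for $|s|\geq1\geq|t|$ and every $\ep>0$.

Let $M^\pm(r_1,r_2)$ be the mean of $u^\pm$ on the torus with radii $r_1,r_2$. The function $u^\pm(as,t/a)-|a|^{\pm\delta}u^\pm(s,t)$ is pluriharmonic and vanishes at $0$. So for $\rho=|a|^i$ with $i\geq0$,
\begin{equation}\label{upper}
\begin{aligned}
M^+(\rho,\rho)&=\rho^{-\delta}M^+(\rho^2,1)\leq C_\ep\rho^{\delta+2\ep},\\
M^-(\rho,\rho)&=\rho^{\delta}M^-(\rho^2,1)=\rho^\delta M^-(0,1).
\end{aligned}
\end{equation}

\emph{Step 4: a lower bound for the growth.} The class $\theta^++\theta^-$ is big. So there is a function $\psi\leq0$ on $X$, not identically $-\infty$, with $T^++T^-+dd^c\psi\geq c\,\omega$. The function $u=u^++u^-+\psi\circ\Phi$ satisfies $dd^cu\geq c\,\Phi^*\omega$ outside the discrete indeterminacy set.

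The Hermitian form $\Phi^*\omega$ has constant positive determinant, because $\Phi^*\Omega=ds\wedge dt$. Its trace is therefore bounded below. Hence $u-c(|s|^2+|t|^2)$ is subharmonic on $\C^2$ for some $c>0$. Taking means on spheres, we get
$$M^+(\rho,\rho)+M^-(\rho,\rho)\geq c\rho^2-C\qquad(\rho\geq1).$$
Comparing with \eqref{upper} gives $\delta\geq2$.\qed

\section{Proofs of the main theorems}\label{secproof}
\subsection{Proof of Theorem \ref{overlap} over $\Qb$}\label{secQ}
Choose $K$ as in \S\ref{secequi}. Let $\Theta_n$ be the set of Galois conjugates over $K$ of elements of $\sS_n(f)\cap\sS_n(g)$. For $\vartheta\in\Theta_n$, let $P_\vartheta\subset\Per^\circ(f)$ and $Q_\vartheta\subset\Per^\circ(g)$ be the sets of fixed points of $f^n$ and of $g^n$ with multiplier $\vartheta$. Put
$$N_n=\sum_{\vartheta\in\Theta_n}\min\{\#P_\vartheta,\#Q_\vartheta\}.$$
By \eqref{hyp} and Theorem \ref{facts}(3), $N_n\geq c\la^n$ for infinitely many $n$. We consider only these $n$.

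Let $\nu_n$ be the sum over $\vartheta$ of the uniform measures on $P_\vartheta\times Q_\vartheta$ with total masses $\min\{\#P_\vartheta,\#Q_\vartheta\}/N_n$. It is invariant under $\Z^2$ and $\Gal(\Qb/K)$, and its marginals have atoms of mass at most $1/N_n$. So $\nu_n$ is a coupling of level $n$. On its support $R_n(x)=R_n(y)$.

Suppose that $f$ and $g$ are not intertwined. Apply Proposition \ref{approx} to $f$ and to $g$, and then Proposition \ref{decor}(3). For every $m$ we get
$$\Var_{\nu_n}R_n(x)=\Cov_{\nu_n}(R_n(x),R_n(y))\leq Ce^{-cm}n+o(n).$$
Hence $\Var_{\nu_n}R_n(x)=o(n)$.

By Proposition \ref{decor}(1), (2) and dominated convergence,
$$\frac1n\Var_{\nu_n}(S_n\varphi_m)\longrightarrow\sum_{j\in\Z}\Cov_\mu(\varphi_m,\varphi_m\circ f^j)=\lim_{N\to\infty}\frac1N\Var_\mu(S_N\varphi_m).$$
By Proposition \ref{approx}, this limit is at most $Ce^{-cm}$. Letting $m\to\infty$ and using the same proposition, we get $\sum_j\Cov_\mu(\varphi,\varphi\circ f^j)=0$. These covariances decay exponentially, so
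$$\Var_\mu(S_N\varphi)=-\sum_{j\in\Z}\min\{|j|,N\}\Cov_\mu(\varphi,\varphi\circ f^j)$$
is bounded.

A function whose Birkhoff sums are bounded in $L^2(\mu)$ is a coboundary. So $\varphi-\chi$ is a coboundary, and $f$ is a Kummer example by Theorem \ref{cob}. This is a contradiction.\qed

\subsection{The structure of intertwined pairs}
Let $X_0$ and $Y_0$ be the surfaces obtained by contracting the periodic curves of $f$ and of $g$. They have only rational double points, and the classes $\theta^\pm$ descend to them. In this subsection, a \emph{cover} is a finite morphism between irreducible normal surfaces that is \'etale in codimension one. We use Kond\=o's theorem \cite{Ko} that a finite group of automorphisms of a K3 surface has order at most $3840$.

\begin{Prop}\label{cover}
Suppose that $f$ is not a Kummer example. There are a Galois cover $\tilde X\to X_0$, a lift $\tilde f$ of $f$, and a group $\sG\subset{\rm Aut}(\tilde X)$ of order at most $3840$ containing the Galois group, with the following property.

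Let $g$ be intertwined with $f$, with $\la(g)=\la(f)$. After replacing $g$ by $g^{-1}$ if necessary, there is a Galois cover $\tilde X\to Y_0$ with group in $\sG$, and a lift $\tilde g$ of $g$, such that $\tilde g^j\tilde f^{-j}\in\sG$ for all $j$. The pullbacks of $\theta_f^\pm$ and $\theta_g^\pm$ to $\tilde X$ are proportional.
\end{Prop}
\begin{proof}
A cover of $X_0$ has rational double points and trivial canonical class, so its minimal resolution is a K3 surface or an abelian surface. Some iterate of $f$ lifts to it, so the second case would make $f$ a Kummer example. Thus Galois covers of $X_0$ have degree at most $3840$. There is therefore a maximal cover $\tilde X$, and $f$ lifts to it.

Let $\sG$ be the group of automorphisms of $\tilde X$ that fix the pullbacks of $\theta_f^+$ and $\theta_f^-$. It fixes a class of positive square on the resolution of $\tilde X$, so it is finite.

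Let $Z$ be invariant under $f^a\times g^b$. We may assume that $a,b>0$. Let $W$ be the normalization of the image of $Z$ in $X_0\times Y_0$. A curve of $W$ contracted by one projection would map onto a periodic curve under the other. A branch curve of either projection would also be periodic. Since $X_0$ and $Y_0$ have no periodic curves, both projections are covers.

Hence $\tilde X$ is also the maximal cover of $W$ and of $Y_0$, and both $g$ and $(f^a\times g^b)|_W$ lift to it. The lift of the latter has exactly one eigenvalue of modulus $>1$ and one of modulus $<1$ on cohomology. So the pullbacks of $\theta_f^\pm$ and $\theta_g^\pm$ are proportional. The remaining assertions follow from the definition of $\sG$.
\end{proof}

\subsection{Proof of Theorem \ref{overlap}: the general case}
Spread out $X$, $Y$, their polarizations, their N\'eron--Severi groups, $f$ and $g$ over a smooth irreducible $\Qb$-variety $B$. The given data form the fiber at a point $t_\infty\in B(\C)$ that lies over the generic point. Choose $t_i\in B(\Qb)$ converging to $t_\infty$, and denote the fibers by $f_i$ and $g_i$. The number $\la$ and the classes $\theta^\pm$ are locally constant in the family.

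\emph{The pair $(f_i,g_i)$ satisfies \eqref{hyp}.} Specialize fixed points along a place of $\overline{\Qb(B)}$ centered at $t_i$. By Hensel's lemma, each saddle of $f_i^n$ is the specialization of exactly one fixed point of $f^n$, and this point is isolated. By Theorem \ref{facts}(4), all but $o(\la^n)$ saddles of $f^n$ therefore specialize injectively to saddles of $f_i^n$. The same holds for $g$, and equal multipliers remain equal.

\emph{For large $i$, the map $f_i$ is not a Kummer example.} We have $\chi>\frac12\log\la$. By Katok's approximation theorem \cite{Kat,ACW}, $f$ has infinitely many saddles with exponent greater than $\frac12\log\la$. Any $39$ of them persist, with this inequality, for large $i$. In a Kummer example all such saddles lie on periodic curves, and Theorem \ref{facts}(3) allows at most $38$.

By \S\ref{secQ}, $f_i$ and $g_i$ are intertwined. After passing to a subsequence and replacing $g$ by $g^{-1}$ if necessary, Proposition \ref{cover} applies to all the pairs $(f_i,g_i)$.

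Let $Z_i\subset X_i\times Y_i$ be the surface corresponding to the image of $\tilde X_i$. Let $\mathcal Z_i$ be the union of its translates under the powers of $f_i\times g_i$. These translates come from the graphs of the elements $\tilde g_i^j\tilde f_i^{-j}\in\sG_i$. So $\mathcal Z_i$ has at most $3840$ components, each of degree at most $3840$ over both factors.

On every component we have numerical relations $\pr_2^*\theta_g^\pm=\kappa_\pm\pr_1^*\theta_f^\pm$, with $\kappa_\pm>0$ independent of the component. The product $\kappa_+\kappa_-$ is the ratio of the two degrees. Translating $\mathcal Z_i$ by a power of $f_i\times{\rm id}$, we may assume that $C^{-1}\leq\kappa_\pm\leq C$.

Let $\mathcal L$ be the polarization of the product. On a resolution of each component, the class $\theta=\pr_1^*(\theta_f^++\theta_f^-)$ satisfies $\theta^2\geq2$ and $\mathcal L\cdot\theta\leq C$. By the Hodge index theorem, $\mathcal L^2\leq C$. So the cycles $\mathcal Z_i$ have bounded degree, and a subsequence converges to an effective cycle $\mathcal Z$ on $X\times Y$. This cycle is invariant under $f\times g$ and satisfies
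$$\mathcal Z\cdot\pr_1^*\theta_f^+\cdot\pr_2^*\theta_g^->0.$$

Some component $Z$ of $\mathcal Z$ satisfies the same inequality, and it is periodic. If $Z$ did not dominate a factor, its image there would be a point or a periodic curve. The intersection number would then vanish, by Theorem \ref{facts}(3). So $Z$ is dominant, and $f$ and $g$ are intertwined. This proves Theorems \ref{overlap} and \ref{main}.\qed

\subsection{Proof of Theorem \ref{finite}}
By Theorem \ref{main}, Proposition \ref{cover} applies to every $g$ isospectral to $f$. The surface $Y$ is the minimal resolution of the quotient of $\tilde X$ by a subgroup of $\sG$. The automorphism $g$, or its inverse, is induced by an element of $\sG\tilde f$. Since $\#\sG\leq3840$, this proves (1).

If there are no periodic curves, then $X_0=X$ and $Y_0=Y$ are simply connected. Both covers are then isomorphisms, and we identify $Y$ with $X$. After replacing $g$ by $g^{-1}$ if necessary, the elements $g^jf^{-j}$ with $0\leq j\leq3840$ lie in $\sG$. Two of them coincide, so $g^a=f^a$ for some $1\leq a\leq3840$. This proves (2).\qed

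\end{document}
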